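\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\OO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\bB}{\mathbf B}
\newcommand{\bg}{\mathbf g}
\DeclareMathOperator{\norm}{N}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\title[Prescribed norms of units]{Constructing extensions with prescribed norms of units}
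\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a number field and $G$ a finite abelian group. We construct extensions $L/K$ with Galois group $G$ in which every unit of $K$ is the norm of a unit, and in which finitely many given elements of $K^\times$ are norms of elements that involve no further primes. For solvable $G$ we obtain the same up to $d$-th powers of ideals, for any given $d$. In particular, there are multiquadratic fields of every degree $2^k$ with a unit of norm $-1$.

The ramified places are selected by means of a reciprocity law for Milnor invariants and the Ramsey theorem of Ne\v set\v ril and R\"odl.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In an extension $L/K$ of number fields, one may ask which elements of $K^\times$ are norms, and which units of $K$ are norms of units. The answers differ already for quadratic fields: $-1$ is a norm from $\Q(\sqrt{34})$, but it is not the norm of a unit. We study the inverse questions, in which the elements and the Galois group are given and $L$ has to be found. For the first question, Frei, Loughran and Newton proved the following by counting, and Frei and Richard \cite{FR} gave a constructive proof.

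\begin{theorem}[{\cite[Theorem 1.1]{FLN}}]\label{thm:old}
For every number field $K$, finite abelian group $G$ and $\alpha_1,\ldots,\alpha_t\in K^\times$, there is a Galois extension $L/K$ with group $G$ from which all $\alpha_i$ are norms.
\end{theorem}

Harpaz and Wittenberg \cite[Theorem 4.16]{HW} extended this to supersolvable groups, with complete splitting at finitely many given places. Demeio \cite{Dem} has since generalised their descent theorem to solvable groups, so we regard the solvable case of Theorem \ref{thm:old} as known.

These results do not control the solutions of the equations $\norm_{L/K}(\beta_i)=\alpha_i$, which may have denominators at places unrelated to $\alpha_i$. Our main theorem removes all such places. We write $\OO_S$ for the ring of $S$-integers of $K$, and $\OO_{L,S}$ for its integral closure in $L$.

\begin{theorem}\label{thm:abelian}
Let $K$ be a number field, $G$ a finite abelian group and $S$ a finite set of places of $K$ containing the archimedean ones. There is a Galois extension $L/K$ with group $G$, completely split at all places in $S$, with the following properties.
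\begin{enumerate}
\item Every $\alpha\in\OO_S^\times$ is the norm of some $\beta\in L^\times$ that is a unit at every finite place at which $\alpha$ is a unit. In particular,
\[
\norm_{L/K}(\OO_L^\times)=\OO_K^\times\quad\text{and}\quad \norm_{L/K}(\OO_{L,S}^\times)=\OO_S^\times .
\]
\item There is an integer $h\geq1$, prime to $|G|$, such that $\alpha^h\in\norm_{L/K}(\OO_L)$ for all $\alpha\in\OO_K\cap\OO_S^\times$.
\end{enumerate}
\end{theorem}

The set of places of $K$ involved in $\beta$ is clearly the smallest possible. There is no hypothesis on the class group of $K$ or on its roots of unity. As far as we know, even the case $K=\Q$, $\alpha=-1$, $G=(\Z/2\Z)^k$ is new for large $k$; see \S\ref{sec:ill}. Extensions with prescribed cohomology or Galois module structure of units are constructed in \cite{Oz,KO}, but there the base field is not given in advance.

For solvable groups, we remove the extra places up to an arbitrarily high power.

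\begin{theorem}\label{thm:solvable}
Let $K$ be a number field, $G$ a finite solvable group, $S$ a finite set of places, $\alpha_1,\ldots,\alpha_t\in K^\times$ and $d\geq1$. There are a Galois extension $L/K$ with group $G$, completely split at all places in $S$, and $\beta_1,\ldots,\beta_t\in L^\times$ with $\norm_{L/K}(\beta_i)=\alpha_i$, such that $d\mid w(\beta_i)$ for every finite place $w$ of $L$ at which $\alpha_i$ is a unit.
\end{theorem}

The case $d=1$ is the known statement. Our proof uses neither descent nor Shafarevich's theorem on solvable Galois groups. We do not prove the natural common generalisation of Theorems \ref{thm:abelian} and \ref{thm:solvable}, namely Theorem \ref{thm:abelian} for solvable $G$. What is missing is explained in \S\ref{sec:limits}.

\subsection*{Outline of the construction}
We work with one prime $p$ at a time. An extension $L$, together with the $\beta_i$ modulo $p^m$-th powers, is described by a homomorphism from the absolute Galois group of $K$ to a semi-direct product. Our conditions on the valuations of the $\beta_i$ then become conditions on the images of inertia groups. This leads in \S\ref{sec:twists} to the notion of a \emph{good twist}.

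Each new ramified place $q$ contributes a generator $x_q$ to the Galois group, and a relation that involves its Frobenius element $y_q$. By Chebotarev's theorem we can choose how $y_q$ depends on the earlier generators, and we record these choices as \emph{labels}. We cannot choose the rest of the presentation. However, a Ramsey argument (\S\ref{sec:supply}) lets us assume that the rest depends on the labels according to a fixed rule. A reciprocity law (\S\ref{sec:rec}) tells us enough about this rule to find labels that give a good twist (\S\ref{sec:choose}). This proves Theorem \ref{thm:solvable}.

For Theorem \ref{thm:abelian}, we need in addition that the $p$-part of the class group of $L$ has exponent less than $p^m$. This follows if a matrix of power residue symbols between the ramified places is as non-degenerate as possible (\S\ref{sec:class}). We construct a large family of such matrices (\S\ref{sec:matrices}), and use the Chevalley--Warning theorem to find a member that comes from a good twist (\S\ref{sec:final}).

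Several of the ideas have predecessors. The coefficients of the $y_q$ are arithmetic Milnor invariants \cite{Mor}, and our reciprocity law is a form of Milnor's cyclic symmetry, close to the higher R\'edei reciprocity of Koymans and Pagano \cite{KP}. Steering an obstruction through its top-degree part is a principle of Smith \cite{Smith}, which is also used in \cite{Dem}. Killing boundedly many obstructions by Chevalley--Warning is familiar from Shafarevich's shrinking procedure \cite[\S 9.6]{NSW}. The matrices in \S\ref{sec:class} are R\'edei matrices.

\section{The construction and the proof of Theorem \ref{thm:solvable}}
\subsection{Notation}
Let $\Gamma$ be the absolute Galois group of $K$. For a place $v$, we write $\Gamma_v\supset I_v$ for a decomposition group and its inertia subgroup, and $\norm v$ for the size of the residue field. Homomorphisms are continuous and generation is topological. We write ${}^ab=aba^{-1}$, and $\gamma_k$ for the $k$-th term of the lower central series. The quotients $\gamma_k/\gamma_{k+1}$ are written additively.

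\subsection{Good twists}\label{sec:twists}
Fix a prime $p$, a finite group $\cH$, a homomorphism $\iota:\Gamma\to\cH$ and a non-trivial $p$-subgroup $P\subset\cH$ normalised by $\iota(\Gamma)$. Fix also a set $\cC\subset P\smallsetminus\{1\}$, whose elements we call \emph{colours}.

Let $n\geq4$ be a power of $p$ divisible by $|P|$, and $\zeta$ a primitive $n$-th root of unity. Let $E/K$ be a finite Galois extension containing $\zeta$, such that $\iota$ factors through $\Delta=\Gal(E/K)$. We write $\kappa$ for the cyclotomic character. Let $\Sigma$ be a finite set of places of $K$ containing those above $p\infty$ and those ramified in $E$. We assume that, for some fixed subgroup $\Delta_1\subset\Delta$,
\begin{equation}\label{eq:gen}
P\text{ is generated by the }{}^{\iota(\delta)}g\text{ with }g\in\cC,\ \delta\in\Delta_1 .
\end{equation}

\begin{definition}
A \emph{good twist} of $\iota$ is a homomorphism $\Phi:\Gamma\to\cH$, together with a finite set $B$ of places outside $\Sigma$ and a surjection $B\to\cC$, $q\mapsto g_q$, such that
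\begin{itemize}
\item $\Phi(\sigma)\in P\iota(\sigma)$ for all $\sigma\in\Gamma$, and $\Phi=\iota$ on $\Gamma_v$ for all $v\in\Sigma$;
\item $\Phi$ is unramified outside $\Sigma\cup B$;
\item $\Phi(I_q)=\Phi(\Gamma_q)=\langle g_q\rangle$ for $q\in B$ and a suitable choice of $\Gamma_q$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:twist}
Good twists exist.
\end{proposition}

The proof occupies \S\S\ref{sec:pres}--\ref{sec:choose}. Let us first see how it is applied.

\subsection{From twists to norms}\label{sec:norms}
Let $\rho_0:\Gamma\to H$ be an epimorphism onto a finite group, with corresponding extension $F/K$. Let $G=P_0\rtimes H$ for a non-trivial finite $p$-group $P_0$. Let $z_1,\ldots,z_t\in F^\times$, $m\geq1$ and $R=\Z/p^m\Z$. By Kummer theory and Shapiro's lemma,
\[
F^\times/F^{\times p^m}=H^1(K,R[H](1)),
\]
so the $z_i$ are represented by a cocycle $a:\Gamma\to R[H]^t\subset R[G]^t$. We take
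\begin{equation}\label{eq:H}
\cH=R[G]^t\rtimes(G\times R^\times),\qquad \iota=(a,\rho_0,\kappa),\qquad \cC=P_0\smallsetminus\{1\},
\end{equation}
and let $P$ be generated by the $\iota(\Gamma)$-conjugates of $P_0$. It is contained in the $p$-group $R[G]^t\rtimes P_0$, and it maps trivially to $R[H]^t\rtimes(H\times R^\times)$. Condition \eqref{eq:gen} holds with $\Delta_1=\Delta$. We take $\Sigma$ so large that the $z_i$ are units outside $\Sigma$.

\begin{lemma}\label{lem:norms}
Let $\Phi=(a',\rho,\kappa)$ be a good twist. Then $\rho$ defines an extension $L\supset F$ with $\Gal(L/K)=G$, in which all places of $F$ above $\Sigma$ split completely. There are $z_i'\in L^\times$ with
\[
\norm_{L/F}(z_i')\in z_iF^{\times p^m}\quad\text{and}\quad \dv(z_i')\equiv\sum_{\mathfrak p}\mathfrak p(z_i)\,\tilde{\mathfrak p}\pmod{p^m}.
\]
Here $\mathfrak p$ runs over the finite places of $F$ above $\Sigma$, $\mathfrak p(\cdot)$ is the valuation, and $\tilde{\mathfrak p}$ is a place of $L$ above $\mathfrak p$ that does not depend on $i$.
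\end{lemma}

\begin{proof}
The map $\rho$ lifts $\rho_0$ and its image contains $\cC$, so it is surjective. It equals $\rho_0$ on $\Gamma_v$ for $v\in\Sigma$, which gives the splitting. The cocycle $a'$ represents elements $z_i'\in L^\times$. The map $R[G]\to R[H]$ induces $\norm_{L/F}$ on cohomology and sends $a'$ to $a$, which gives the norms.

On the absolute Galois group of $L$, the coordinates of $a'$ are the Kummer characters of the conjugates of the $z_i'$. For $v\notin\Sigma$, the cocycle $a'$ vanishes on $I_v$, so all valuations above $v$ are divisible by $p^m$. For $v\in\Sigma$, we have $a'=a$ on $\Gamma_v$. Let $w$ be the place of $L$ given by $\Gamma_v$. Then, modulo $p^m$-th powers, $z_i'$ agrees locally with $z_i$ at the places in the orbit $Hw$, and with $1$ at the other places above $v$. As $\rho(\Gamma_v)\subset H$, this orbit contains exactly one place above each place of $F$ over $v$.
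\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:solvable}, assuming Proposition \ref{prop:twist}]
It is enough to prove, for all $d$, the weaker statement in which we only require $\norm_{L/K}(\beta_i)\in\alpha_iK^{\times d}$. Indeed, if $\norm_{L/K}(\beta_i)=\alpha_i\eta^{d|G|}$, we can replace $\beta_i$ by $\beta_i\eta^{-d}$. The weaker statement passes to quotients of $G$, by taking norms to subfields.

We use induction on $|G|$, the trivial group being clear. The Fitting subgroup of a non-trivial solvable group is not contained in its Frattini subgroup. Hence $G$ has a normal $p$-subgroup $P_0$, for some $p$, and a proper subgroup $H$ with $G=P_0H$. So $G$ is a quotient of $P_0\rtimes H$, and it suffices to treat this group.

We may assume that $d=p^md'$ with $m\geq1$ and $p\nmid d'$. Let $F$ and $z_1,\ldots,z_t$ solve the problem for $H$, and apply Lemma \ref{lem:norms} with $\Sigma\supset S$. Choose integers $j\equiv1$, $k\equiv0\bmod p^m$ with $j\equiv0$, $k|P_0|\equiv1\bmod d'$. Then $L$ and $\beta_i=z_i'^{\,j}z_i^k$ solve the problem for $P_0\rtimes H$.
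\end{proof}

\subsection{Presentations}\label{sec:pres}
We return to the setting of \S\ref{sec:twists}. Let $B$ be a finite set of places outside $\Sigma$ that split completely in $E$. Write $\cG(B)$ for the Galois group over $K$ of the maximal pro-$p$ extension of $E$ unramified outside $\Sigma\cup B$, and $\cG^E(B)$ for the kernel of $\cG(B)\to\Delta$. It is well known that $\cG^E(\emptyset)$ is a finitely presented pro-$p$ group and that the $\Gamma_v$ are finitely generated \cite{NSW}. Fix finitely many $s_i\in\Gamma$ that generate $\cG(\emptyset)$.

For any finite set $B$, consider the free profinite group on symbols $s_i$ and $x_q$, $q\in B$. Map it onto $\Delta$, sending each $x_q$ to $1$, and replace the kernel by its maximal pro-$p$ quotient $\cF^E(B)$. Call the resulting group $\cF(B)$ and its elements \emph{words}. For $B'\subset B$, let $w\mapsto w|_{B'}$ be the retraction onto $\cF(B')$ that kills the $x_q$ with $q\notin B'$.

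Fix lifts $\hat\delta\in\cF(\emptyset)$ of the $\delta\in\Delta$, with $\hat1=1$, and a basis of $\cF^E(\emptyset)$, whose elements we call \emph{old letters}. Then $\cF^E(B)$ is the free pro-$p$ group on the old letters and the $x_{q,\delta}={}^{\hat\delta}x_q$. We call the latter the \emph{letters of $q$}.

Fix also finitely many pairs $(\sigma_j,f_j)\in\Gamma\times\cF(\emptyset)$ whose two entries have the same image in $\cG(\emptyset)$. We choose them so that the $f_j$ with $\sigma_j=1$ normally generate the kernel of $\cF(\emptyset)\to\cG(\emptyset)$, and so that each $\Gamma_v$ with $v\in\Sigma$ is generated by some of the $\sigma_j$.

A \emph{presentation} on a set $B$ of places as above consists of the following.
\begin{itemize}
\item For each $q\in B$, a choice of $\Gamma_q$ and of an element $x_q\in I_q$ that multiplies the $n$-th roots of a uniformiser by $\zeta$. This defines a map $\cF(B)\to\cG(B)$.
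\item Words $y_q\in\cF^E(B)$ that represent Frobenius elements in $\Gamma_q$.
\item Words $r_j\in\cF^E(B)$ with $r_j|_\emptyset=1$, such that $r_jf_j$ represents $\sigma_j$.
\end{itemize}
The $x_{q,\delta}$ normally generate the kernel of $\cG^E(B)\to\cG^E(\emptyset)$. Hence $\cF(B)\to\cG(B)$ is surjective, by the Frattini argument.

\begin{lemma}\label{lem:pres}
The kernel of $\cF(B)\to\cG(B)$ is normally generated by the words $r_jf_j$ with $\sigma_j=1$ and the tame relations $y_qx_qy_q^{-1}x_q^{-\norm q}$, $q\in B$.
\end{lemma}

\begin{proof}
Let $\mathcal X$ be the quotient of $\cF(B)$ by these relations, and $\mathcal T\subset\mathcal X$ the normal closure of the $x_q$. Then $\mathcal X/\mathcal T=\cG(\emptyset)$. As $\norm q\equiv1\bmod p$, the Frattini quotient of $\mathcal T$ is a quotient of
\[
\bigoplus_{q\in B}\F_p[[\cG(\emptyset)/\langle y_q\rangle]] .
\]
Let $\mathcal T_0$ be the kernel of $\cG(B)\to\cG(\emptyset)$. Since $\Sigma$ contains the places above $p\infty$, the arithmetic Riemann existence theorem \cite[Theorem 10.5.1]{NSW} applies. It says that $\mathcal T_0$ is the free pro-$p$ product of the inertia groups, each isomorphic to $\Z_p$, at the places of its fixed field above $B$. Thus $\mathcal T_0$ is free pro-$p$, and its Frattini quotient is the displayed module. The surjection $\mathcal T\to\mathcal T_0$ is therefore bijective on Frattini quotients, and hence bijective.
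\end{proof}

Given a colouring $q\mapsto g_q$ of $B$, define $\Phi:\cF(B)\to\cH$ by $s_i\mapsto\iota(s_i)$ and $x_q\mapsto g_q$. It kills the old letters and maps $\cF^E(B)$ into $P$. Put $Y_q=\Phi(y_q)$. By Lemma \ref{lem:pres}, $\Phi$ descends to a good twist as soon as all colours occur and
\begin{equation}\label{eq:goal}
Y_q\in\langle g_q\rangle\ \text{ for all }q\in B,\qquad \Phi(r_j)=1\ \text{ for all }j.
\end{equation}

\subsection{Expansions}
Let $c_0$ be the nilpotency class of $P$. Let $U_k$ be the group of upper unitriangular $k\times k$ matrices over $\Z/n\Z$. Put $u_0=|U_{c_0+2}|$ and $c=u_0n^{u_0}$.

The \emph{expansion} of $w\in\cF^E(B)$ is obtained by substituting $1+X$ for each letter $x$, in the algebra of non-commutative polynomials over $\Z/n\Z$ modulo terms of degree $>c$. We write $\mu(M;w)$ for the coefficient of a monomial $M$. The words with expansion $1$ form an open characteristic subgroup $\cN$ of $\cF^E(B)$. Every homomorphism from $\cF^E(B)$ to a $p$-group of order at most $c$ kills $\cN$, because the $c$-th power of the augmentation ideal of such a group over $\F_p$ vanishes. This applies to $P$ and to $U_k$ for $k\leq c_0+2$.

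For non-empty $e\subset B$, call $w\in\cF^E(B)$ \emph{$e$-full} if $w|_{B\smallsetminus\{q\}}\in\cN$ for all $q\in e$. These words form a normal subgroup of $\cF(B)$. Two words of $\cF^E(B)$ differ by an $e$-full word if and only if their expansions agree on all monomials that miss some $q\in e$, that is, contain no letter of $q$.

\begin{lemma}\label{lem:full}
Let $|e|=k$. Modulo $\cN\gamma_{k+1}\cF^E(B)$, an $e$-full word is a product of commutators of weight $k$, each containing exactly one letter of each $q\in e$.
\end{lemma}

\begin{proof}
We work in $\cF^E(B)/\cN$. Let $\pi_q$ be the endomorphism that kills the letters of $q$. The group $\gamma_j/\gamma_{j+1}$ is generated by commutators of $j$ letters. On it, $\prod_{q\in e}(1-\pi_q)$ kills the commutators that miss some $q\in e$, and it fixes the others. It also fixes the class of any $e$-full word in $\gamma_j$. Apply this for $j=1,\ldots,k$.
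\end{proof}

In particular, for $k\leq c_0$, the degree $k$ part of the expansion of such a word $w$ is a multilinear Lie polynomial. We have $\Phi(w)\in\gamma_kP$, and the class of $\Phi(w)$ modulo $\gamma_{k+1}P$ is obtained by evaluating this polynomial at $X_{q,\delta}={}^{\iota(\delta)}g_q$.

\subsection{Labels}
For $1\leq k\leq c_0$, let $\Lambda_k$ be the group of Lie polynomials over $\Z/n\Z$ in variables $X_{i,\delta}$, with $1\leq i\leq k$ and $\delta\in\Delta_1$, that have degree one in each index $i$. For $\theta\in\Lambda_k$ and $\bg=(g_1,\ldots,g_k)\in\cC^k$, let $\theta[\bg]\in\gamma_kP/\gamma_{k+1}P$ be the value of $\theta$ at $X_{i,\delta}={}^{\iota(\delta)}g_i$. By \eqref{eq:gen},
\begin{equation}\label{eq:span}
\text{every element of }\gamma_kP/\gamma_{k+1}P\text{ has the form }\sum_{\bg\in\cC^k}\theta_\bg[\bg]\text{ with }\theta_\bg\in\Lambda_k.
\end{equation}
For each $\theta\in\Lambda_k$, fix a word $w_\theta$ whose expansion is $1+\theta$ up to terms of higher degree, and which is a product of commutators containing exactly one letter $x_{i,\delta}$, $\delta\in\Delta_1$, for each $i$. We take $w_0=1$.

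A \emph{labelled set} is a finite linearly ordered set $B$ with a label $\theta_e\in\Lambda_{|e|-1}$ for each subset $e$ with $2\leq|e|\leq c_0+1$. We identify the indices of the variables in $\theta_e$, in order, with the elements of $e$ other than $\max e$. For $q\in B$, put
\[
w_q=\prod_{\max e=q}w_{\theta_e},
\]
with the factors in lexicographic order. Subsets of labelled sets are labelled sets, and the formation of $w_q$ commutes with restriction.

A \emph{realisation} of a labelled set is an identification of its elements with places, together with a presentation, such that for all $q\in B$
\begin{align}
&y_q|_{\{q'\,:\,q'<q\}}\text{ and }w_q\text{ have the same expansion, and}\label{eq:own}\\
&\textstyle\sum_{\delta\in\Delta}\mu(X_{q,\delta};y_q)\equiv0\pmod p.\label{eq:diag}
\end{align}
A realisation restricts to a realisation of every subset.

\subsection{Supply of places}\label{sec:supply}
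\begin{lemma}\label{lem:real}
Every labelled set has a realisation.
\end{lemma}

\begin{proof}
Suppose that we have realised the set $B'$ of elements before $q$. The quotient of $\cG(B')$ by the image of $\cN$ is finite. By Chebotarev's theorem there is a place $q\notin\Sigma\cup B'$, with a choice of $\Gamma_q$, whose Frobenius element in this quotient is $w_q$. This place splits in $E$, and its Frobenius element in $\cG(B')$ is represented by a word with the same expansion as $w_q$.

Choose $x_q$. The kernel of $\cG(B'\cup\{q\})\to\cG(B')$ is the image of the normal closure of $x_q$. Multiplying the word just found and all earlier words by elements of this normal closure, we obtain a presentation on $B'\cup\{q\}$. Finally, multiply $y_q$ by a power of $x_q$ to achieve \eqref{eq:diag}.
\end{proof}

In a realisation, the \emph{record} of a subset $e$ with $1\leq|e|\leq c+1$ is the list of the expansions of the words $y_q|_e$, $q\in e$, and $r_j|_e$. Here we identify $e$ with $\{1,\ldots,|e|\}$, so there are only finitely many possible records. The records determine the expansions of all $y_q$ and $r_j$.

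A \emph{rule} assigns a possible record to each isomorphism class of non-empty labelled sets with at most $c+1$ elements. A realisation \emph{obeys} the rule if all its subsets have the assigned records.

\begin{lemma}\label{lem:rule}
There is a rule such that every labelled set has a realisation obeying it.
\end{lemma}

\begin{proof}
We use the Ramsey theorem for finite ordered set systems of Ne\v set\v ril and R\"odl \cite{NR} and Abramson and Harrington \cite{AH}. For labelled sets it reads as follows. Given $\mathbf A$, $\bB$ and $s\geq1$, there is $\bB'$ such that, for every partition of the subsets of $\bB'$ isomorphic to $\mathbf A$ into $s$ classes, there is a subset isomorphic to $\bB$ in which all copies of $\mathbf A$ belong to one class.

Apply this successively to the finitely many $\mathbf A$ with at most $c+1$ elements. Realise the resulting set by Lemma \ref{lem:real}, and partition its subsets by their records. This shows that every labelled set has a realisation that obeys some rule.

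There are only finitely many rules. If each of them failed for some labelled set, then all of them would fail for a labelled set containing all these counter-examples, which is a contradiction.
\end{proof}

We fix such a rule, and from now on all realisations obey it. Then the expansions of the $y_q$ and $r_j$ depend only on the labelled set. Once colours are given, so do $Y_q$ and $\Phi(r_j)$. Let us evaluate the expansions in $\F_p[P]$, and group the monomials by the elements of $B$ that occur in them. We obtain
\begin{equation}\label{eq:local}
Y_q=\sum_{e\ni q}A(e,q),\qquad\Phi(r_j)=1+\sum_{e\neq\emptyset}A_j(e).
\end{equation}
The sums run over subsets $e\subset B$ with $|e|\leq c+1$. Each term depends only on the isomorphism class of the coloured labelled set $e$, and on the position of $q$ in it.

\subsection{A reciprocity law}\label{sec:rec}
For $\theta\in\Lambda_k$, consider the labelled set $\{0<1<\cdots<k\}$ in which the whole set has label $\theta$ and all other labels vanish. Compare its word $y_0$ with the word $y_0$ that belongs to $\theta=0$. By the rule, they differ by a $\{1,\ldots,k\}$-full word. Let $\theta^*$ be the difference of the degree $k$ parts of their expansions. It is a multilinear Lie polynomial in the letters of $1,\ldots,k$.

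\begin{lemma}\label{lem:rec}
The map $\theta\mapsto\theta^*$ is a bijection $\Lambda_k\to\Lambda_k$.
\end{lemma}

\begin{proof}
Let $e_0=\{0,\ldots,k-1\}$. Realise the labelled set $B=e_0\cup\{q,q'\}$, with $k-1<q<q'$, whose only non-zero label is $\theta$ on $e_0\cup\{q\}$. Let $Z_0=x_{0,1}$, and let $Z_1,\ldots,Z_{k-1}$ be letters of $1,\ldots,k-1$, one of each, in any order. We use the same symbols for the corresponding variables. For $\delta\in\Delta$, let ${}^\delta\theta$ be obtained from $\theta$ by replacing each $X_{i,\delta'}$ by $X_{i,\delta\delta'}$. We will show that
\begin{equation}\label{eq:rec}
\mu(Z_1\cdots Z_{k-1}X_{k,\delta};\theta^*)=\kappa(\delta)^{-1}\mu(Z_0Z_1\cdots Z_{k-1};{}^\delta\theta).
\end{equation}
A multilinear Lie polynomial is determined by the coefficients of the monomials that end with a given index, and these coefficients can be chosen freely. The same holds for the monomials that begin with a given index. Thus \eqref{eq:rec} implies the lemma.

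\emph{Step 1.} We construct a homomorphism $u:\cG^E(e_0)\to U_{k+1}$, with rows and columns indexed by $0,\ldots,k$, whose entry $u_{j,j+1}$ is $1$ on $Z_j$ and $0$ on all other letters of elements of $e_0$.

Start from the trivial homomorphism, with diagonal blocks of size one, and treat the $i\in e_0$ in increasing order. Let $Z_j$ be the chosen letter of $i$, and $\mathfrak q$ the corresponding place of $E$. Let $E_1/E$ be cut out by the homomorphism constructed so far. Any unramified cyclic extension of $E_1$ of degree dividing $n$ has a normal closure over $E$ of $p$-power degree at most $c$. Since $w_i=1$, condition \eqref{eq:own} shows that $\mathfrak q$ splits completely in all these fields. Hence there is $\varpi\in E_1^\times$ whose divisor is, modulo $n$, a single place above $\mathfrak q$.

Let $u_1,u_2$ be the two diagonal blocks that meet between $j$ and $j+1$. Multiply the Kummer character of $\varpi$ by the matrix unit in position $(j,j+1)$, and take the corestriction from $E_1$ to $E$. This is a class with values in $\Hom(u_2,u_1)$, and we use it to join the two blocks into one. The new entry $u_{j,j+1}$ is the Kummer character of $\norm_{E_1/E}(\varpi)$, whose divisor is $\mathfrak q$ modulo $n$. After rescaling by a unit, it has the required values. No ramification is introduced outside $\Sigma\cup\{0,\ldots,i\}$.

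\emph{Step 2.} Let $\cF^E(B)$ act through $u$ on $M=(\Z/n\Z)^{k+1}$, with basis $a_0,\ldots,a_k$, and let $M'=\langle a_0\rangle$. Define a cocycle $\xi:\cF^E(B)\to M$ by
\[
\xi(x_{q,\delta})=a_k,\qquad\xi(x_{q',\delta})=-a_k,\qquad\xi=0\text{ on all other letters}.
\]
Then $\xi(w)$ is the sum, over all monomials $X_1\cdots X_l$ in letters $x_1,\ldots,x_l$ that are old or belong to $e_0$, of
\[
\bigl(\mu(X_1\cdots X_lX_{q,\delta};w)-\mu(X_1\cdots X_lX_{q',\delta};w)\bigr)\,(u(x_1)-1)\cdots(u(x_l)-1)a_k .
\]
This term lies in $\langle a_0,\ldots,a_{k-l}\rangle$.

Identify both $e_0\cup\{q\}$ and $e_0\cup\{q'\}$ with $\{0,\ldots,k\}$. By the rule, the two restrictions of $r_jf_j$ differ by a $\{0,\ldots,k\}$-full word. The same then holds for all products of conjugates of the $(r_jf_j)^{\pm1}$ by elements of $\cF(\emptyset)$. If such a product $w$ lies in $\cF^E(B)$, only terms with $l\geq k$ contribute, so $\xi(w)\in M'$.

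Now let $x=x_{i,\delta'}$ and $y={}^{\hat\delta'}y_i$, for some $i\in B$ and $\delta'\in\Delta$. We compute $\xi$ on the tame relation $yxy^{-1}x^{-\norm i}$.
\begin{itemize}
\item If $i\in e_0$, the value is $(1-u(x)^{\norm i})\xi(y)$. The two restrictions of $y$ differ by a $(\{0,\ldots,k\}\smallsetminus\{i\})$-full word, so $\xi(y)\in\langle a_0,a_1\rangle$. Hence the value is $0$ unless $x=Z_0$. In that case it is $-\mu(Z_1\cdots Z_{k-1}X_{k,\delta};\theta^*)a_0$.
\item If $i\in\{q,q'\}$, the value is $(u(y)-1)\xi(x)$. By \eqref{eq:own}, it is $0$ unless $x=x_{q,\delta}$. In that case it is $\mu(Z_0\cdots Z_{k-1};{}^\delta\theta)a_0$.
\end{itemize}

\emph{Step 3.} By Lemma \ref{lem:pres} and Step 2, $\xi$ induces a cocycle $\cG^E(B)\to M/M'$ that vanishes on the decomposition groups above $\Sigma$. Consider its image under the connecting map in $H^2(E,M')$, which we identify with $\operatorname{Br}(E)[n]$ by means of $\zeta$. This class is trivial at all places that are not above $B$.

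At the place belonging to $x_{i,\delta'}$, the local invariant is $\pm\kappa(\delta')^{-1}$ times the value of $\xi$ on the tame relation, with a sign that does not depend on the place. The factor appears because $x_{i,\delta'}$ multiplies the $n$-th roots of a uniformiser by $\zeta^{\kappa(\delta')}$. The sum of the invariants is zero, and this is \eqref{eq:rec}.
\end{proof}

We can now describe the effect of changing one label.

\begin{lemma}\label{lem:change}
In a coloured labelled set, change the label of one subset $e$, with $|e|=k+1$, from $\theta$ to $\theta'$. Then each $Y_q$ changes by an element of $\gamma_kP$. Its class modulo $\gamma_{k+1}P$ is
\begin{enumerate}
\item zero, if $q\notin e$;
\item determined by $\theta'$, the coloured labelled set $e$ and the position of $q$, if $q\in e$;
\item $(\theta'-\theta)[\bg]$, if $q=\max e$;
\item $\theta'^*[\bg]$, if $q=\min e$, $\theta=0$ and all proper subsets of $e$ have label $0$.
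\end{enumerate}
In {\rm(3)} and {\rm(4)}, $\bg$ is the sequence of colours of $e\smallsetminus\{q\}$.
\end{lemma}

\begin{proof}
Only the records of sets containing $e$ can change. So $y_q$ changes by an $(e\smallsetminus\{q\})$-full word. Lemma \ref{lem:full} gives the first assertion, (1) and (2). Part (3) follows from \eqref{eq:own}, and (4) from the definition of $\theta'^*$.
\end{proof}

\subsection{Choosing the labels}\label{sec:choose}
The \emph{sum} of a sequence of coloured labelled sets is their disjoint union, ordered one after the other, with label $0$ on all subsets that meet several summands. Call a coloured labelled set \emph{null} if, for each isomorphism class of coloured labelled sets with between $1$ and $c+1$ elements, the number of its subsets in this class is divisible by $p$.

By \eqref{eq:local}, deleting a null summand changes neither the $\Phi(r_j)$ nor the $Y_q$ for $q$ in the other summands. In particular, $\Phi(r_j)=1$ for a null set.

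Fix a power $N>c+1$ of $p$. The sum of $N$ copies of any coloured labelled set is null. Indeed, the number of subsets in a given class is an integral combination of the binomial coefficients $\binom Nj$ with $1\leq j\leq c+1$.

In view of \eqref{eq:goal}, the next lemma completes the proof of Proposition \ref{prop:twist}, and hence of Theorem \ref{thm:solvable}.

\begin{lemma}\label{lem:null}
There is a null set $\bB$ in which every colour occurs and $Y_q=1$ for all $q$.
\end{lemma}

\begin{proof}
For $k=1,\ldots,c_0+1$, we construct a null set $\bB_k$ that contains every colour and has $Y_q\in\gamma_kP$ for all $q$. For $\bB_1$, take $N$ copies of a set with one element of each colour and all labels $0$.

Given $\bB_k$, let $\mathbf D$ be the sum of $3N$ copies of it, divided into three consecutive groups $D_1,D_2,D_3$ of $N$ copies each. As $\bB_k$ is null, every copy $q$ of an element $b\in\bB_k$ has $Y_q=Y_b$. By \eqref{eq:span}, we can write
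\begin{equation}\label{eq:correct}
-Y_b=\sum_{\bg\in\cC^k}\theta_{b,\bg}[\bg]\quad\text{in }\gamma_kP/\gamma_{k+1}P.
\end{equation}
For each $\bg$ and $i$, choose a subset $e_{\bg,i}\subset D_i$ with colour sequence $\bg$, whose $k$ elements lie in distinct copies of $\bB_k$. For all $b$ and $\bg$, we introduce the following labels.
\begin{itemize}
\item If $q$ is a copy of $b$ in $D_i$, with $i=2,3$, give $e_{\bg,i-1}\cup\{q\}$ the label $\theta_{b,\bg}$.
\item If $q$ is a copy of $b$ in $D_1$, give $\{q\}\cup e_{\bg,3}$ the label $\theta$ with $\theta^*=\theta_{b,\bg}$. It exists by Lemma \ref{lem:rec}.
\end{itemize}
These sets are distinct and had label $0$ before, and their proper subsets still have label $0$. Call the result $\mathbf D'$.

We compute modulo $\gamma_{k+1}P$, using Lemma \ref{lem:change}. The labels introduced for $q$ change $Y_q$ by \eqref{eq:correct}. They may also affect the elements of the sets $e_{\bg,i}$. But the $N$ copies of $b$ in one group all have the same effect on such an element, and $|P|$ divides $N$, so these effects cancel. Thus $Y_q\in\gamma_{k+1}P$ for all $q\in\mathbf D'$.

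Let $\bB_{k+1}$ be the sum of $N$ copies of $\mathbf D'$. It is null. Consider an element $q$ of one copy. Replacing the other copies by $\mathbf D$ does not change $Y_q$ modulo $\gamma_{k+1}P$, by Lemma \ref{lem:change}(1). Deleting them afterwards does not change $Y_q$ at all, since they are then sums of null sets. Hence $Y_q\in\gamma_{k+1}P$ in $\bB_{k+1}$ as well.
\end{proof}

\section{Proof of Theorem \ref{thm:abelian}}
\subsection{Set-up}
Until the last step of \S\ref{sec:conclusion}, $G$ is a non-trivial abelian $p$-group. We may enlarge $S$, so we assume that it contains the places above $p$ and that $\OO_S$ is a principal ideal domain. Let $\alpha_1,\ldots,\alpha_t$ represent a basis of $\OO_S^\times/\OO_S^{\times p}$. With $h_K$ the class number of $K$, fix $m$ such that
\begin{equation}\label{eq:m}
p^m>h_K\,p\,|G|^2 .
\end{equation}
We use the data \eqref{eq:H} with $F=K$, $P_0=G$ and $z_i=\alpha_i$. We take $n$ divisible by $p^m$, and
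\[
E=K\bigl(\zeta,\alpha_1^{1/p^m},\ldots,\alpha_t^{1/p^m}\bigr),\qquad\Sigma=S,\qquad\Delta_1=\Gal(E/K(\mu_p)).
\]
For $g\in G$, we have ${}^{\iota(\delta)}g\cdot g^{-1}=(1-g)a(\delta)\in R[G]^t$. The $\alpha_i$ remain independent modulo $p$-th powers in $K(\mu_p)$, so $a(\Delta_1)$ spans $R^t$. It follows that \eqref{eq:gen} holds, and that $P=I^t\rtimes G$, where $I\subset R[G]$ is the augmentation ideal.

For $\theta\in\Lambda_1$, let $\epsilon(\theta)\in\F_p$ be the sum of its coefficients. Taking $\theta=pX_{1,1}$ and $\theta=X_{1,\delta}-X_{1,1}$, we see that
\begin{equation}\label{eq:eps}
\ker(P/\gamma_2P\to G/G^p)\text{ is generated by the }\theta[g]\text{ with }g\in\cC,\ \epsilon(\theta)=0.
\end{equation}

\subsection{Linking numbers}
Consider a realisation of a labelled set $B$. At each $q\in B$, all $S$-units are $p$-th power residues and $\norm q\equiv1\bmod p$. As in \cite[\S 2]{FR}, class field theory gives a character $\chi_q:\Gamma\to\F_p$ that is ramified only at $q$, is trivial on $\Gamma_v$ for $v\in S$, and has $\chi_q(x_q)=1$. Since $\Pic(\OO_S)=0$, the $\chi_q$ form a basis of the characters $\Gamma\to\F_p$ that are split at $S$ and unramified outside $B$.

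Put $\lambda_{qq'}=\chi_{q'}(y_q)$. As $y_q|_\emptyset\in\cN$, this equals $\sum_\delta\mu(X_{q',\delta};y_q)$ modulo $p$. Hence, for any colouring,
\begin{equation}\label{eq:image}
\text{the image of }Y_q\text{ in }G/G^p\text{ is }\sum_{q'\in B}\lambda_{qq'}g_{q'} .
\end{equation}

\begin{lemma}\label{lem:link}
We have $\lambda_{qq}=0$, and $\lambda_{qq'}=\lambda_{q'q}=\epsilon(\theta_{\{q,q'\}})$ for $q\neq q'$.
\end{lemma}

\begin{proof}
Let $q'<q$ and $\theta=\theta_{\{q,q'\}}$. Conditions \eqref{eq:diag} and \eqref{eq:own} give $\lambda_{qq}=0$ and $\lambda_{qq'}=\epsilon(\theta)$.

Let $\nu\in H^1(K,\mu_p)$ be the Kummer class of a generator of the prime ideal $q'$ of $\OO_S$. Over $K(\mu_p)$, it is a character that is unramified outside $S\cup\{q'\}$. We identify $\zeta^{n/p}$ with $1\in\F_p$. Then $\nu(x_{q',\delta})=1$ for all $\delta\in\Delta_1$, and \eqref{eq:own} gives $\nu(y_q)=\epsilon(\theta)$.

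The class $\chi_q\cup\nu$ is trivial away from $q$ and $q'$. At $i\in\{q,q'\}$, its invariant is $\chi_q(x_i)\nu(y_i)-\chi_q(y_i)\nu(x_i)$, up to a common sign. The invariants sum to zero, so $\nu(y_q)=\chi_q(y_{q'})=\lambda_{q'q}$.
\end{proof}

We can now sharpen Lemma \ref{lem:null}: the set $\bB$ can be chosen such that
\begin{equation}\label{eq:unlinked}
\lambda_{qq'}=0\quad\text{for all }q,q'\in\bB .
\end{equation}
Indeed, non-zero labels on pairs are introduced only in the step $k=1$ of its proof. In $\bB_1$, all $Y_b$ have trivial image in $G/G^p$, by \eqref{eq:image} and Lemma \ref{lem:link}. By \eqref{eq:eps}, we may therefore take $\epsilon(\theta_{b,g})=0$ in \eqref{eq:correct}. Moreover, $\epsilon(\theta^*)=\epsilon(\theta)$ by \eqref{eq:rec}.

\subsection{Bounding the class group}\label{sec:class}
Let $B$ be a set coloured by $\cC=G\smallsetminus\{1\}$, in which all colours occur. Let $V=\F_p^B$. For $J\subset\cC$, let $V_J$ be the subspace of vectors supported on the elements with colour in $J$. Let
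\[
\cK=\{(\phi(g_q))_{q\in B}:\phi\in\Hom(G,\F_p)\}\subset V.
\]
Call a symmetric matrix $\ell=(\ell_{qq'})$ over $\F_p$ \emph{admissible} if, for every non-empty $J\subset\cC$, the restriction to $V_J$ of the bilinear form $\ell$ has radical $\cK\cap V_J$. Taking $J=\cC$, we see that then $\ell\cK=0$.

\begin{lemma}\label{lem:class}
Let $\Phi=(a',\rho,\kappa)$ be a good twist that comes from a realisation of $B$, and let $L$ be the extension defined by $\rho$. Suppose that there are Frobenius elements $y_q'\in\Gamma_q$ with $\rho(y_q')=1$, such that the matrix $\ell_{qq'}=\chi_{q'}(y'_q)$ is admissible. Then $p|G|^2$ annihilates the $p$-part $C_S$ of $\Pic(\OO_{L,S})$.
\end{lemma}

\begin{proof}
Let $\psi:G\to\overline\Q_p^\times$ be a character. Let $\OO_\psi$ be the ring generated over $\Z_p$ by its values, $\varpi$ a uniformiser of $\OO_\psi$, and $W=\OO_\psi[1/p]/\OO_\psi$, on which $\Gamma$ acts through $\psi\rho$. We claim that $p|G|$ annihilates $\Hom_G(C_S,W)$.

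An element $f$ of this group is an invariant class in $H^1(L,W)$, unramified everywhere and trivial above $S$. Its corestriction $\xi\in H^1(K,W)$ restricts to $|G|f$. By the double coset formula, $\xi$ is trivial on all inertia groups, and on $\Gamma_v$ for $v\in S$. If $\psi=1$, this forces $\xi=0$, as $\Pic(\OO_S)=0$.

So assume that $\psi\neq1$. Put $J=G\smallsetminus\ker\psi$, and let $B_J$ be the set of $q\in B$ with $g_q\in J$. For $q\in B_J$, the restriction of $\xi$ to $\Gamma_q$ is inflated from $H^1(\Gamma_q/I_q,W^{I_q})$, and $p$ annihilates $W^{I_q}$. Hence $p\xi$ lies in the group $\mathrm{Sel}$ of classes that are trivial on all inertia groups and on $\Gamma_v$ for $v\in S\cup B_J$. We show that $\mathrm{Sel}=0$.

An element of $\mathrm{Sel}$ killed by $\varpi$ is the image of a character $\eta:\Gamma\to W[\varpi]=\F_p$. If the element is trivial on a subgroup, then $\eta$ is a coboundary there, so $\eta$ vanishes on the intersection of this subgroup with $\ker(\psi\rho)$. Thus $\eta$ is split at $S$ and unramified outside $B_J$, and $\eta(y_q')=0$ for $q\in B_J$. In other words, $\eta=\sum b_q\chi_q$ for a vector $(b_q)$ in the radical of $\ell$ on $V_J$.

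By admissibility, $\eta=\phi\rho$ for some $\phi\in\Hom(G,\F_p)$ that vanishes on all colours outside $J$, that is, on $\ker\psi$. So our element is inflated from $H^1(\psi(G),W)$. This group is zero, since $\psi(G)$ is cyclic and a generator minus $1$ acts surjectively on $W$. This proves the claim.

By duality, $p|G|$ annihilates $C_S\otimes_{\Z_p[G]}\OO_\psi$ for all $\psi$. The maximal order $\mathfrak M$ of $\Q_p[G]$ is a product of rings $\OO_\psi$, and $|G|\mathfrak M\subset\Z_p[G]$. Hence multiplication by $|G|$ on $C_S$ factors through $C_S\otimes_{\Z_p[G]}\mathfrak M$, and the lemma follows.
\end{proof}

\subsection{Supply of matrices}\label{sec:matrices}
Prescribing an admissible matrix will disturb a bounded number of the conditions \eqref{eq:goal}. To restore them, we need many admissible matrices, arranged in a linear family.

\begin{lemma}\label{lem:matrices}
Let $r\geq1$. If every colour occurs sufficiently often in $B$, in terms of $r$ and $G$, there are symmetric matrices $\ell^{(1)},\ldots,\ell^{(r)}$ such that $\ell(\tau)=\sum_i\tau_i\ell^{(i)}$ is admissible for all non-zero $\tau\in\{0,1\}^r$.
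\end{lemma}

\begin{proof}
Let $V^0\subset V$ be the space of vectors that are constant on each colour. Single out one element of each colour $g$, and let $V^g$ be the space of vectors supported on the other elements of this colour. Then
\[
\cK\subset V^0,\qquad V_J=(V^0\cap V_J)\oplus\bigoplus_{g\in J}V^g .
\]
For each non-empty $J$, fix a symmetric form $\beta_J$ on $V^0/\cK$ that is non-degenerate on the image of $V^0\cap V_J$.

We will construct forms on $V^0/\cK\oplus\bigoplus_gV^g$ that depend linearly on $\tau$ and vanish on $V^0/\cK\times V^0/\cK$. For all $\tau\neq0$ and $J\neq\emptyset$, the restriction to $\bigoplus_{g\in J}V^g$ will be non-degenerate, and eliminating this space will leave the Schur complement $\beta_J$ on $V^0/\cK$. The pull-backs of these forms to $V$ are then admissible.

Schur complements of mutually orthogonal blocks add up. Every symmetric form on $V^0/\cK$ is a linear combination of forms $\phi\otimes\phi$ with $\phi$ linear, also for $p=2$. So it suffices to construct, for given $\tau_0$, $J_0$, $\phi$ and $s\in\F_p^\times$, a block that contributes $s\,\phi\otimes\phi$ for $(\tau,J)=(\tau_0,J_0)$, and $0$ for all other pairs.

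For indeterminates $\omega_1,\ldots,\omega_r$ and $b_g$, $g\in\cC$, put $\omega_\tau=\sum\tau_i\omega_i$ and $b_J=\sum_{g\in J}b_g$. The rational functions
\[
F_{\tau,J}=\frac1{\omega_\tau}\cdot\frac{b_J}{1+b_J}\qquad(\tau\in\{0,1\}^r\smallsetminus\{0\},\ J\neq\emptyset)
\]
are linearly independent over $\F_p$. Indeed, the first factors have distinct polar hyperplanes, so do the second factors, and the two involve different variables. Hence we can specialise the indeterminates in a finite field $\F\supset\F_p$ so that all $\omega_\tau$, $b_g$ and $1+b_J$ are non-zero and the $F_{\tau,J}$ remain linearly independent. Choose $\eta\in\F^\times$ such that $\Tr_{\F/\F_p}(\eta F_{\tau,J})$ is $-s$ for $(\tau_0,J_0)$ and $0$ otherwise. Choose $i$ with $(\tau_0)_i=1$.

Our block is $\F^{\cC}$, where the $g$-th factor is a summand of $V^g$. On it we put the form
\[
\Tr_{\F/\F_p}\Bigl(\frac{\omega_\tau}\eta\Bigl(\sum_g\frac{y_gy_g'}{b_g}+\sum_gy_g\sum_gy_g'\Bigr)\Bigr),
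\]
and we pair $v\in V^0/\cK$ with $y\in\F^\cC$ by $\tau_i\phi(v)\Tr_{\F/\F_p}(\sum_gy_g)$. The $J\times J$ matrix $\operatorname{diag}(b_g^{-1})+\mathbf 1\mathbf 1^T$ is invertible, and the entries of its inverse add up to $b_J/(1+b_J)$. So the block is non-degenerate on $\F^J$, and its Schur complement is $-\tau_i\Tr_{\F/\F_p}(\eta F_{\tau,J})\,\phi\otimes\phi$, as required.

The total dimension of these blocks is bounded in terms of $r$ and $G$. So we may assume that they have a complement of dimension at least $r$ in each $V^g$. Identify this complement with a finite field, and choose $\omega_1',\ldots,\omega_r'$ in it that are linearly independent over $\F_p$. Make it orthogonal to everything else, and give it the form $\Tr(\sum_i\tau_i\omega_i'yy')$, which is non-degenerate for $\tau\neq0$.
\end{proof}

\subsection{Choosing the matrix}\label{sec:final}
\begin{proposition}\label{prop:adm}
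There is a good twist that satisfies the hypotheses of Lemma \ref{lem:class}.
\end{proposition}

\begin{proof}
Fix $\bB$ as in Lemma \ref{lem:null}, satisfying \eqref{eq:unlinked}. Let $r$ be large; in this proof, \emph{bounded} means bounded independently of $r$. Let $B$ be a sum of more than $c_0$ copies of $\bB$, so many that Lemma \ref{lem:matrices} applies. As $\bB$ is null, $B$ has $Y_q=1$ and $\Phi(r_j)=1$ for all $q$ and $j$.

Let $B_0$ be the union of the first $c_0$ copies. Its size is bounded. For each $k\leq c_0$ and $\bg\in\cC^k$, fix a subset $e_\bg\subset B_0$ with colour sequence $\bg$. Fix also, for each element of each $\gamma_kP/\gamma_{k+1}P$, a representation \eqref{eq:span}. We take the zero representation for $0$. For elements of the kernel in \eqref{eq:eps}, we take one with $\epsilon(\theta_g)=0$ for all $g$.

For each $\tau\in\{0,1\}^r$, we modify the labels of $B$. We lift the entries of $\ell(\tau)$ to $\{0,\ldots,p-1\}$, and at each stage we write
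\[
D_q=Y_q\,g_q^{\ell_{qq}(\tau)}\in P.
\]
First, add $\ell_{qq'}(\tau)X_{1,1}$ to the label of each pair $\{q,q'\}$. By Lemma \ref{lem:link}, we now have
\begin{equation}\label{eq:lambda}
\lambda_{qq'}=\ell_{qq'}(\tau)\quad\text{for }q\neq q'.
\end{equation}
By \eqref{eq:image} and $\ell(\tau)\cK=0$, every $D_q$ has trivial image in $G/G^p$.

Then, for $k=1,\ldots,c_0$ in turn, suppose that $D_q\in\gamma_kP$ for all $q\notin B_0$. For each such $q$, take the fixed representation $-D_q=\sum_\bg\theta_\bg[\bg]$ in $\gamma_kP/\gamma_{k+1}P$, and add $\theta_\bg$ to the label of $e_\bg\cup\{q\}$. This set has no element outside $B_0$ other than its maximum $q$. So Lemma \ref{lem:change} shows that now $D_q\in\gamma_{k+1}P$ for all $q\notin B_0$. The step $k=1$ preserves \eqref{eq:lambda}, by our choice of representations.

At the end, $D_q=1$ for all $q\notin B_0$. There remain the boundedly many conditions
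\begin{equation}\label{eq:remain}
D_q=1\quad(q\in B_0),\qquad\Phi(r_j)=1\quad(\text{all }j).
\end{equation}
They hold for $\tau=0$, since no label is changed in this case.

Say that a map from $\{0,1\}^r$ to a set of bounded size has \emph{bounded degree} if the indicator function of each fibre is given by a polynomial over $\F_p$ of bounded degree. Any function of boundedly many such maps again has bounded degree. So does a sum of arbitrarily many such maps with values in $\F_p[P]$, given a common bound for their degrees, because the coordinates of the sum are polynomials of bounded degree.

The entries of $\ell(\tau)$ have bounded degree. If all labels have bounded degree at some stage, then so do all $Y_q$ and $\Phi(r_j)$, by \eqref{eq:local}, and hence so do all labels at the next stage. There are only $c_0+1$ stages. Thus \eqref{eq:remain} is a system of boundedly many polynomial equations of bounded degree in $\tau$.

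Substitute $\tau_i=T_i^{p-1}$. For large $r$, the Chevalley--Warning theorem gives a non-zero solution in $\F_p^r$, and hence a solution $\tau\neq0$ of \eqref{eq:remain}. Realise the corresponding labelled set. It satisfies \eqref{eq:goal}, so we get a good twist. The Frobenius elements $y_q'=y_qx_q^{\ell_{qq}(\tau)}$ have $\Phi(y_q')=1$. By \eqref{eq:lambda} and $\lambda_{qq}=0$, their matrix $(\chi_{q'}(y_q'))$ is $\ell(\tau)$, which is admissible.
\end{proof}

\subsection{Conclusion}\label{sec:conclusion}
Let $L$ come from Proposition \ref{prop:adm}. By Lemma \ref{lem:norms}, it has group $G$ and is split at $S$. For $\alpha\in\OO_S^\times$, put $\mathfrak d_\alpha=\sum_vv(\alpha)\tilde v$, where $v$ runs over the finite places in $S$. The $\alpha_i$ generate $\OO_S^\times$ modulo $p^m$-th powers. So the same lemma gives $z\in L^\times$ and a divisor $\mathfrak b$ with
\begin{equation}\label{eq:z}
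\norm_{L/K}(z)\in\alpha K^{\times p^m},\qquad\dv(z)=\mathfrak d_\alpha+p^m\mathfrak b .
\end{equation}

Let $C$ be the $p$-part of the class group of $L$. Applying \eqref{eq:z} to a generator $\alpha$ of $v^{h_K}$, we see that $h_K$ times the class of $\tilde v$ in $C$ lies in $p^mC$. The same holds for the conjugates of $\tilde v$. The quotient of $C$ by the classes of the places above $S$ is $C_S$, so Lemma \ref{lem:class} yields $h_Kp|G|^2C\subset p^mC$. By \eqref{eq:m}, this forces $p^{m-1}C=0$.

Let $h$ be the prime-to-$p$ part of the class number of $L$. Then $hp^{m-1}\mathfrak b=\dv(y)$ for some $y\in L^\times$. The element $z_\alpha=z^hy^{-p}$ satisfies
\[
\dv(z_\alpha)=h\mathfrak d_\alpha,\qquad\norm_{L/K}(z_\alpha)=\alpha^h\eta^p\quad\text{for some }\eta\in K^\times .
\]
The places in $S$ are split, so the norm of $\mathfrak d_\alpha$ is $\dv(\alpha)$. Hence $\eta$ is a unit.

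If $\alpha$ is a unit, then so is $z_\alpha$. This shows that the group $\OO_K^\times/\norm_{L/K}(\OO_L^\times)$, which is annihilated by $|G|$, is $p$-divisible. It is therefore trivial. For general $\alpha$, we can thus multiply $z_\alpha$ by a unit to achieve
\begin{equation}\label{eq:exact}
\norm_{L/K}(z_\alpha)=\alpha^h,\qquad\dv(z_\alpha)=h\mathfrak d_\alpha .
\end{equation}

Finally, let $G\neq1$ be any finite abelian group. For each $p$ dividing $|G|$, we have constructed a field $L_p$ for the Sylow $p$-subgroup, with $h_p$ and $z_{\alpha,p}$ as in \eqref{eq:exact}. The compositum $L$ of the $L_p$ has group $G$ and is split at $S$. The product $z=\prod_pz_{\alpha,p}$ has norm $\alpha^h$, where $h=\sum_ph_p[L:L_p]$ is prime to $|G|$. It is a unit wherever $\alpha$ is, and it is integral if $\alpha$ is. This proves part (2) of Theorem \ref{thm:abelian}. For part (1), take $\beta=z^i\alpha^j$ with $ih+j|G|=1$. \qed

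\section{Illustrations}\label{sec:ill}
\subsection{Units of norm $-1$}
For $K=\Q$ and $G=\Z/2\Z$, the equality $\norm_{L/K}(\OO_L^\times)=\OO_K^\times$ expresses the solubility of a negative Pell equation. For biquadratic fields, infinite families with a unit of norm $-1$ go back to Kubota. Dummit and Kisilevsky \cite{DK} give further families, and they show that real multiquadratic fields of large degree can lack arbitrarily many unit signatures. In the opposite direction, we obtain the following.

\begin{corollary}
Every finite abelian group $G$ is the Galois group of a totally real field $L/\Q$ with a unit of norm $-1$, in which finitely many given primes split completely. If $G$ is a $2$-group, then $L$ has units of all signatures, so its narrow and ordinary class groups coincide.
\end{corollary}

\begin{proof}
The first assertion is Theorem \ref{thm:abelian} for $K=\Q$. The signatures form a free $\F_2[G]$-module of rank one, and the signature of a unit of norm $-1$ has augmentation $1$. If $G$ is a $2$-group, the ring $\F_2[G]$ is local, so this signature is a generator.
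\end{proof}

\subsection{Limits of the method}\label{sec:limits}
For solvable $G$, passing from Theorem \ref{thm:solvable} to actual units as in \S\ref{sec:conclusion} requires a bound for the exponent of the $p$-part of the class group of $L$ that is smaller than $p^m$. Our proof of such a bound, in Lemma \ref{lem:class}, uses that all irreducible representations of $G$ have dimension one. We have no replacement for non-abelian groups.

We also do not obtain $h=1$ in Theorem \ref{thm:abelian}(2), because we have no control over the part of the class group of $L$ that is prime to $|G|$. At the places in $S$ we prescribe only complete splitting, whereas \cite{FLN,FR} allow more general local conditions in Theorem \ref{thm:old}. Finally, the Ramsey theorem makes our construction far too large to be run on a computer, unlike that of \cite{FR}.

\end{document}
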